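\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\ind}{\mathbf 1}
\newcommand{\intr}{\operatorname{int}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{An $O(d\,2^d)$ bound for Hadwiger's covering problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every convex body in $\R^d$ can be covered by at most
$2000\,d\,2^d$ smaller positive homothetic copies of itself. The best
previous bound was $(1+o(1))2^d d\log d$, due to Rogers for centrally
symmetric bodies and to Gorodzha in general. Our result is new in both
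cases. We choose the translates at random, with intensity proportional to
the square of Gorodzha's covering density. Points with a large Macbeath
region then receive surplus coverage, while points with a small Macbeath
region lie in a set small enough for a union bound without a logarithmic
loss.
\end{abstract}

\section{Introduction}

A convex body is a compact convex subset of $\R^d$ with nonempty interior.
Throughout, $d\ge2$. Write $|A|$ for volume and $N(A,D)$ for the least
number of translates of $D$ that cover $A$. Put
\[
 H(K)=\min_{0<\lambda<1}N(K,\lambda K),\qquad H(d)=\sup_K H(K),
\]
where the supremum is over convex bodies in $\R^d$. By
Boltyanski~\cite{Bol}, $H(K)$ is also the illumination number of $K$. The
cube shows that $H(d)\ge2^d$, and Hadwiger's conjecture~\cite{Had} asserts
equality. The planar case is due to Levi~\cite{Levi}; for dimension three
see the recent preprint~\cite{AHZ}.

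\subsection*{Previous bounds}
Rogers~\cite{Rog} proved in 1957 that the translative covering density of
every convex body satisfies $\theta(K)\le d\log d+d\log\log d+5d$. One has
$H(K)\le\theta(K)|K-K|/|K|$, see~\cite{RZ}. For centrally symmetric $K$
this gives
\begin{equation}\label{eq:rogers}
 H(K)\le2^d\theta(K)\le 2^d(d\log d+d\log\log d+5d),
\end{equation}
and in general it gives $H(d)=O(4^d\sqrt d\log d)$. The general bound was
improved by Huang, Slomka, Tkocz and Vritsiou~\cite{HSTV}, and by Campos,
van Hintum, Morris and Tiba~\cite{CHMT}. The latter work, combined with
the solution of the slicing problem by Klartag and Lehec~\cite{KL}, gives
$H(d)\le(4-\varepsilon)^d$ for large $d$.

In September 2026, Gorodzha~\cite{Gor} proved Nasz\'odi's fractional
illumination conjecture~\cite{Nas} by minimizing an overlap energy. He also
showed that, for all convex bodies $K$ and $0<\delta<1/2$,
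\begin{equation}\label{eq:gor}
 N\bigl(K,(1-\delta)K\bigr)\le
 1+\left\lceil d\left(\frac{2-2\delta}{1-2\delta}\right)^d
 \log\left(\frac4\delta+2\right)\right\rceil ,
\end{equation}
and hence $H(d)\le2^d(d\log d+d\log\log d+O(d))$. To our knowledge this is
the best bound to date (see the recent accounts in~\cite{RSS,Sch}), and no
bound of order $o(2^dd\log d)$ was known even for centrally symmetric
bodies.

\subsection*{New results}
We remove the logarithmic factor.

\begin{theorem}\label{thm:main}
For every convex body $K\subset\R^d$ and every $0<\delta<1/2$,
\begin{equation}\label{eq:new}
 N\bigl(K,(1-\delta)K\bigr)\le
 2000\,d\left(\frac{2-2\delta}{1-2\delta}\right)^d .
\end{equation}
Consequently
\[
 H(d)\le2000\,d\,2^d .
\]
\end{theorem}

For $d\ge4$, the choice $\delta=1/d$ shows that $O(d\,2^d)$ copies suffice
even with the fixed ratio $1-1/d$. Theorem~\ref{thm:main} is a special case
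of an inequality for two bodies.

\begin{theorem}\label{thm:two}
For all convex bodies $K,T\subset\R^d$,
\[
 N(2K,K+T)\le2000\,d\,\frac{|K+T|}{|T|}.
\]
\end{theorem}

Indeed, $T=(1-2\delta)K$ gives $K+T=2(1-\delta)K$, which proves
\eqref{eq:new}. Letting $\delta\downarrow0$ gives the bound on $H(d)$.

We have not optimized the constant, and the improvement on $H(d)$ is one of
asymptotic order. A factor $O(d)$ still separates it from the conjecture.
A recent preprint~\cite{OAI} constructs centrally symmetric bodies with
$\theta(K)\ge c\,d\log d$. In view of that result, our bound cannot be
obtained by improving the covering density in \eqref{eq:rogers}, even in
the symmetric case.

\subsection*{Outline}
The factor $d\log d$ in the earlier bounds is the logarithm of the size of a
fine net in $K$. We show that almost all of this net is much easier to
cover than its worst points.

To each $x\in K$ we attach an integer $n(x)\ge1$. It measures the longest
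segment centred at $x$ that almost fits in $K$. Gorodzha's argument gives
a covering density $\rho$, and it also bounds $\int\rho^2$
(Lemma~\ref{lem:energy}). We use $\rho^2$ in place of $\rho$. This covers
the point $2x$ with weight at least a constant times $\sqrt{n(x)}$
(Lemma~\ref{lem:surplus}). On the other hand, at the relevant scale the
points with $n(x)=n$ occupy only $(Cn)^{Cd}$ cells
(Lemma~\ref{lem:few}). A Poisson process covers a whole cell almost as
reliably as it covers one point (Lemma~\ref{lem:holes}). For intensity
$\alpha d\rho^2$ the union bound therefore has essentially the form
$\sum_n(Cn)^{Cd}e^{-c\alpha d\sqrt n}$, which is small for a constant
$\alpha$.

Lemma~\ref{lem:energy} is a variant of Gorodzha's
argument~\cite[Proposition~1]{Gor}. Lemma~\ref{lem:few} counts Macbeath
regions~\cite{Mac} by packing sets in a polar body, an idea used in the
work of Arya, Arya, da Fonseca and Mount~\cite{AAFM,AFM}.
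Lemma~\ref{lem:holes} counts the corners of the uncovered region, a
classical method in coverage theory~\cite{Hall,Jan}.

\subsection*{Notation and standard tools}
We write $B_2^j$ for the Euclidean unit ball of $\R^j$ and $\omega_j$ for
its volume. Recall that $\omega_d\le(2\pi e/d)^{d/2}\le(5/\sqrt d)^d$.
The orthogonal projection onto a subspace $E$ is $\pi_E$, and
$A^\circ=\{f:\ip fx\le1\text{ for all }x\in A\}$.
We use the following classical results. For (a)--(d) see~\cite{Schneider}.

\begin{itemize}
\item[(a)] For a convex body $T$, the function $z\mapsto|T\cap(T+z)|$ is
log-concave. This follows from the Brunn--Minkowski inequality.
\item[(b)] (Rogers--Shephard~\cite{RS}.) Every convex body $P$ satisfies
$|P-P|\le\binom{2d}d|P|\le4^d|P|$.
\item[(c)] (Blaschke--Santal\'o.) Every convex body $S=-S$ satisfies
$|S||S^\circ|\le\omega_d^2$.
\item[(d)] For finitely many $w_i\in\R^j$, the zonotope
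$\sum_i[-w_i/2,w_i/2]$ has support function
$z\mapsto\frac12\sum_i|\ip{w_i}z|$ and volume
$\frac1{j!}\sum_{i_1,\dots,i_j}|\det(w_{i_1},\dots,w_{i_j})|$.
\item[(e)] (Petty~\cite{Petty}, see also~\cite{GP}.) Every
$d$-dimensional convex polytope has an invertible linear image of volume
one whose facet areas $s_i$ and outer unit normals $v_i$ satisfy
$\sum_is_iv_iv_i^{\mathsf T}=\frac1d\bigl(\sum_is_i\bigr)\mathrm{Id}$.
\item[(f)] (The Mecke equation~\cite[Chapter~4]{LP}.) If $\Xi$ is a Poisson
process on $\R^d$ with integrable intensity function $p$, and $F\ge0$ is
measurable, then
\[
 \EE\sum_{\substack{y_1,\dots,y_j\in\Xi\\ \text{distinct}}}
 F(y_1,\dots,y_j,\Xi)
 =\int\EE F\bigl(y_1,\dots,y_j,\Xi\cup\{y_1,\dots,y_j\}\bigr)
 \prod_{l=1}^jp(y_l)\,dy_l .
\]
\end{itemize}

\section{Normalization}\label{sec:norm}

It suffices to prove Theorem~\ref{thm:two} for polytopes. To see this, take a
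polytope $T'\subset\intr T$ with volume as close to $|T|$ as desired.
Choose $\eta>0$ with $T'+\eta B_2^d\subset T$, and a polytope $K'$ with
$K\subset K'\subset K+\eta B_2^d$. Then $K'+T'\subset K+T$, so
$N(2K,K+T)\le N(2K',K'+T')$ and $|K'+T'|\le|K+T|$.

From now on $K$ and $T$ are polytopes. The theorem is unchanged when one
invertible linear map is applied to both bodies, so we assume that $T$ is
in the position described in (e). In particular $|T|=1$. With $s_i,v_i$
the facet areas and normals of $T$, define
\[
 \|z\|_*=\frac12\sum_is_i|\ip{v_i}z|,\qquad
 \Pi=\sum_i\Bigl[-\frac{s_iv_i}2,\frac{s_iv_i}2\Bigr],\qquad
 \sigma=\frac{\sum_is_i}{2\sqrt d},\qquad B=\sigma^{-1}B_2^d .
\]
Thus $\Pi$ is the projection body of $T$, the norm $\|\cdot\|_*$ has unit
ball $\Pi^\circ$, and $\|\theta\|_*=\vol_{d-1}(\pi_{\theta^\perp}T)$ for
every Euclidean unit vector $\theta$. Let $g(z)=|T\cap(T+z)|$.

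\begin{lemma}\label{lem:norm}
For all $z\in\R^d$,
\begin{equation}\label{eq:g}
 1-\|z\|_*\le g(z)\le e^{-\|z\|_*}.
\end{equation}
Moreover,
\begin{equation}\label{eq:ball}
 \|z\|_*\le\sigma\|z\|_2\qquad\text{and}\qquad|\Pi|\ge3^{-d}|B^\circ| .
\end{equation}
In particular, $\|z\|_*\le1$ for $z\in B$.
\end{lemma}

\begin{proof}
Let $\theta$ be a unit vector, and let $\ell(y)$ be the length of
$T\cap(y+\R\theta)$. For $t\ge0$,
\[
 g(t\theta)=\int_{\pi_{\theta^\perp}T}(\ell(y)-t)_+\,dy .
\]
Hence $g(t\theta)\ge1-t\|\theta\|_*$, and the right derivative of
$g(t\theta)$ at $t=0$ is $-\|\theta\|_*$. Since $g(0)=1$, log-concavity
gives the upper bound in \eqref{eq:g}.

Put $s=\sum_is_i$. By Cauchy--Schwarz and (e),
$\|z\|_*\le\frac12\sqrt s\sqrt{s/d}\,\|z\|_2=\sigma\|z\|_2$.
The volume bound is known~\cite{Ball,GP}, and has the following short
proof. A determinant of unit vectors has absolute value at most one. So
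(d) and the Cauchy--Binet formula give
\[
 |\Pi|\ge\sum_{i_1<\dots<i_d}s_{i_1}\cdots s_{i_d}
 \det(v_{i_1},\dots,v_{i_d})^2
 =\det\Bigl(\sum_is_iv_iv_i^{\mathsf T}\Bigr)
 =\Bigl(\frac{2\sigma}{\sqrt d}\Bigr)^d .
\]
Finally, $|B^\circ|=\sigma^d\omega_d\le(5\sigma/\sqrt d)^d$.
\end{proof}

Put $K^+=K+\frac14B$. For $x\in K$ define
\begin{equation}\label{eq:n}
 R(x)=\max\bigl\{\|\xi\|_*:\ x-\xi\in K,\ x+\xi\in K^+\bigr\},
 \qquad n(x)=\lfloor R(x)\rfloor+1 .
\end{equation}
The set of admissible $\xi$ is compact and convex, and contains $0$.

\section{The square of the covering density}

\begin{lemma}\label{lem:energy}
There is a Borel function $\rho:\R^d\to[0,\infty)$ such that
\[
 \int_{\R^d}\rho^2\le\frac{16}9|K+T|
 \qquad\text{and}\qquad
 \int_{w-T}\rho\ge1\quad\text{for every }w\in K^+ .
\]
\end{lemma}

\begin{proof}
Let $\mathcal C$ be the closed convex hull in $L^2(\R^d)$ of the functions
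$\ind_{w-T}$, $w\in K^+$. Consider a finite convex combination
$\varphi=\sum_ic_i\ind_{w_i-T}$, and put $\psi=\sum_ic_i\ind_{w_i+T}$.
Since $g$ is even,
\[
 \int\varphi^2=\sum_{i,j}c_ic_j\,g(w_i-w_j)=\int\psi^2 .
\]
Write $w_i=x_i+\zeta_i$ with $x_i\in K$ and $\zeta_i\in\frac14B$. By
Lemma~\ref{lem:norm},
\[
 |(w_i+T)\cap(K+T)|\ge|(w_i+T)\cap(x_i+T)|=g(\zeta_i)\ge\tfrac34 .
\]
Thus $\int_{K+T}\psi\ge3/4$, and Cauchy--Schwarz gives
$\int\varphi^2\ge9/(16|K+T|)$. This bound extends to all of $\mathcal C$
by continuity.

Let $\Phi$ be the element of $\mathcal C$ of least norm. It is nonnegative
almost everywhere, and $\int\Phi\varphi\ge\int\Phi^2$ for all
$\varphi\in\mathcal C$. Take $\rho$ to be a nonnegative Borel
representative of $\Phi/\int\Phi^2$. Then $\int\rho^2=1/\int\Phi^2$, and
$\int\rho\varphi\ge1$ for all $\varphi\in\mathcal C$.
\end{proof}

Fix such a function $\rho$. We have no useful pointwise bound on it, so we
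divide the set $\{\rho>1/2\}$ into the layers
\[
 D_k=\bigl\{y:\ \tfrac12k^8<\rho(y)\le\tfrac12(k+1)^8\bigr\},
 \qquad k=1,2,\dots
\]
Since $k+1\le2k$,
\begin{equation}\label{eq:layer}
 \rho^2\le2^{14}k^{16}\quad\text{on }D_k .
\end{equation}

\begin{lemma}\label{lem:surplus}
Let $x\in K$ and $n=n(x)$. There are an integer $k\ge1$ and a set $W$,
which is a union of $n$ translates of $-T$, such that
\[
 W\subset2x-(K+T)\qquad\text{and}\qquad
 \int_{W\cap D_k}\rho^2\ge\frac{k\sqrt n}{20}.
\]
\end{lemma}

\begin{proof}
Since $n-1\le R(x)$, there is a vector $u$ with $\|u\|_*=1$ such that
$x-iu\in K$ and $x+iu\in K^+$ for $i=0,\dots,n-1$. (If $n=1$, any $u$ of
norm one will do.) Put
\[
 W=\bigcup_{i=0}^{n-1}(x+iu-T),\qquad
 \varphi=\frac1n\sum_{i=0}^{n-1}\ind_{x+iu-T}.
\]
The identity $x+iu-T=2x-\bigl((x-iu)+T\bigr)$ shows that
$W\subset2x-(K+T)$.

We have $0\le\varphi\le\ind_W$ and $\int\varphi=1$.
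Lemma~\ref{lem:energy} gives $\int\rho\varphi\ge1$, and \eqref{eq:g} gives
\[
 \int\varphi^2\le\frac1{n^2}\sum_{i,j=0}^{n-1}e^{-|i-j|}\le\frac3n .
\]
The set $\{\rho\le1/2\}$ contributes at most $1/2$ to $\int\rho\varphi$.
Since $\sum_{k\ge1}1/(4k^2)<1/2$, some $k$ satisfies
\[
 \int_{D_k}\rho\varphi\ge\frac1{4k^2}.
\]
Let $m=\int_{W\cap D_k}\rho^2$. Using $\rho>k^8/2$ on $D_k$ and
$\varphi\le\ind_W$, we get
\[
 m\ge\frac{k^8}2\int_{D_k}\rho\varphi\ge\frac{k^6}8 .
\]
By Cauchy--Schwarz, $1/(16k^4)\le m\int\varphi^2$, so also
$m\ge n/(48k^4)$. Multiplying the two bounds gives $m^2\ge k^2n/384$, and
$384<20^2$.
\end{proof}

\section{Points with a small Macbeath region}

\begin{lemma}\label{lem:few}
For every $n\ge1$, the set $A_n=\{x\in K:n(x)=n\}$ is contained in a
compact set $E_n$ with
\[
 |E_n+B|\le\bigl(2^{19}n^2\bigr)^d|B| .
\]
\end{lemma}

\begin{proof}
We may assume that $A_n$ is nonempty. Let $K_1=K+\frac18B$. For $x\in A_n$
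put
\[
 M_x=(K_1-x)\cap(x-K_1),\qquad P_x=(K_1-x)^\circ .
\]
The set $x+M_x$ is the Macbeath region of $K_1$ at $x$. Since
$K_1-x\supset\frac18B$, we have $P_x\subset8B^\circ$.

\emph{Step 1: $P_x$ contains a large symmetric body.}
Let $\xi\in M_x$. Write $x-\xi=y+\zeta$ with $y\in K$ and
$\zeta\in\frac18B$. Then
\[
 x-(\xi+\zeta)=y\in K,\qquad x+(\xi+\zeta)\in K_1+\tfrac18B=K^+ .
\]
By \eqref{eq:n}, $\|\xi\|_*\le R(x)+\frac18\le2n$. Thus
$M_x\subset2n\Pi^\circ$. Taking polars and using $0\in P_x$, we obtain
\[
 \frac1{2n}\Pi\subset M_x^\circ=\conv(P_x\cup-P_x)\subset P_x-P_x .
\]
By (b) and \eqref{eq:ball},
$|P_x|\ge(8n)^{-d}|\Pi|\ge(24n)^{-d}|B^\circ|$.

We now use Stein's averaging argument~\cite{Stein}. The function
$z\mapsto|P_x\cap(z-P_x)|$ is supported on $2P_x$ and has integral
$|P_x|^2$. So it is at least $2^{-d}|P_x|$ at some point $z=2f_x$. The
origin-symmetric convex body $S_x=(P_x-f_x)\cap(f_x-P_x)$ then satisfies
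\begin{equation}\label{eq:S}
 f_x+S_x\subset P_x,\qquad|S_x|\ge(48n)^{-d}|B^\circ| .
\end{equation}
Also $S_x\subset\frac12(P_x-P_x)\subset8B^\circ$. Polarity and (c), with
$|B||B^\circ|=\omega_d^2$, give
\begin{equation}\label{eq:Spolar}
 B\subset8S_x^\circ,\qquad|S_x^\circ|\le(48n)^d|B| .
\end{equation}

\emph{Step 2: packing in the polar.}
Choose a maximal family $x_1,\dots,x_N\in A_n$ for which the sets
$f_{x_i}+\frac12S_{x_i}$ are pairwise disjoint. These sets lie in
$8B^\circ$, and each has volume at least $(96n)^{-d}|B^\circ|$. So a
maximal family exists and $N\le(768n)^d$.

Let $x\in A_n$. By maximality, for some $i$ there is a point
\[
 f\in\bigl(f_x+\tfrac12S_x\bigr)\cap\bigl(f_{x_i}+\tfrac12S_{x_i}\bigr).
\]
By \eqref{eq:S}, $f\in P_x$, and $f+h/2\in P_{x_i}$ for every
$h\in S_{x_i}$. Both $x$ and $x_i$ lie in $K_1$, so
\[
 \ip f{x_i-x}\le1,\qquad\ip{f+h/2}{x-x_i}\le1 .
\]
Adding these inequalities gives $\ip h{x-x_i}\le4$ for all $h\in S_{x_i}$.
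Hence
\[
 A_n\subset E_n:=\bigcup_{i=1}^N\bigl(x_i+4S_{x_i}^\circ\bigr).
\]
By \eqref{eq:Spolar},
\[
 |E_n+B|\le\sum_{i=1}^N|12S_{x_i}^\circ|\le(768n)^d(576n)^d|B| ,
\]
and $768\cdot576<2^{19}$.
\end{proof}

\section{Covering a cube by a Poisson process}

The next lemma is independent of the preceding sections. It bounds the
probability that a cube contains any uncovered point, without passing to a
net and without shrinking the covering body.

\begin{lemma}\label{lem:holes}
Let $\Omega$ be the interior of a $d$-dimensional convex polytope, and let
$a,b>0$. Let $W$ be a compact set with
$\vol_{d-1}(\pi_{\theta^\perp}W)\le a$ for every unit vector $\theta$. Let
$p$ be a Borel function with $0\le p\le b\ind_W$, and let $\Xi$ be a
Poisson process with intensity function $p$. If $Q$ is a closed cube of
side $s=\sqrt d/(ab)$ and $x_0\in Q$, then
\[
 \PP(Q\not\subset\Xi+\Omega)\le\exp\Bigl(6d-\int_{x_0-\Omega}p\Bigr).
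\]
\end{lemma}

\begin{proof}
Put $m(x)=\int_{x-\Omega}p$. A fixed point $x$ lies outside $\Xi+\Omega$
with probability $e^{-m(x)}$. Every line parallel to $x-x_0$ meets
$(x_0-\Omega)\setminus(x-\Omega)$ in a set of length at most
$\|x-x_0\|_2$. Since $Q$ has diameter $d/(ab)$, it follows that
\begin{equation}\label{eq:lip}
 m(x)\ge m(x_0)-ab\|x-x_0\|_2\ge m(x_0)-d\qquad(x\in Q).
\end{equation}

\emph{Step 1: a zonotope bound.}
Let $F_1,\dots,F_r$ be the facets of $\overline\Omega$, with outer unit
normals $u_1,\dots,u_r$. Define
\[
 q_i(x)=\int_{F_i}p(x-z)\,d\vol_{d-1}(z).
\]
Fix a unit vector $\theta$. The facets with $\ip{u_i}\theta>0$ have
projections to $\theta^\perp$ with disjoint interiors. The same holds for
the facets with $\ip{u_i}\theta<0$. The projection of $F_i$ has Jacobian
$|\ip{u_i}\theta|$. Hence
\[
 \frac12\sum_iq_i(x)|\ip{u_i}\theta|
 \le b\vol_{d-1}\bigl(\pi_{\theta^\perp}(x-W)\bigr)\le ab .
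\]
Thus the zonotope $\sum_iq_i(x)[-u_i/2,u_i/2]$ lies in $abB_2^d$. Project it
to a subspace $E$ of dimension $j\ge1$ and apply (d). This gives
\begin{equation}\label{eq:zon}
 \frac1{j!}\sum_{i_1,\dots,i_j}
 \bigl|\det(\pi_Eu_{i_1},\dots,\pi_Eu_{i_j})\bigr|
 \prod_{l=1}^jq_{i_l}(x)\le(ab)^j\omega_j ,
\end{equation}
where determinants are taken in an orthonormal basis of $E$.

\emph{Step 2: a nonempty uncovered set has a corner.}
Let $G$ be a face of $Q$ of dimension $j\ge1$, possibly $Q$ itself. Let $E$
be the $j$-dimensional linear subspace parallel to $G$. A \emph{witness
for $G$} is an ordered tuple $((y_1,i_1),\dots,(y_j,i_j))$ such that
\begin{itemize}
\item $y_1,\dots,y_j$ are distinct points of $\Xi$;
\item $\pi_Eu_{i_1},\dots,\pi_Eu_{i_j}$ are linearly independent;
\item some $x\in G\setminus(\Xi+\Omega)$ satisfies $x-y_l\in F_{i_l}$ for
$l=1,\dots,j$.
\end{itemize}
By linear independence, the conditions $x\in G$ and $x-y_l\in F_{i_l}$
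determine $x$ uniquely. Let $N_G$ be the number of witnesses for $G$.

The set $\Xi$ is almost surely finite. Suppose that the compact set
$U=Q\setminus(\Xi+\Omega)$ is nonempty. We claim that either $U$ contains a
vertex of $Q$, or $N_G\ge(\dim G)!$ for some face $G$ of positive
dimension.

Choose $x\in U$ maximizing $\|x\|_2$, and let $G$ be the face of $Q$
containing $x$ in its relative interior. Assume that $j=\dim G\ge1$. For
each $y\in\Xi$ with $x-y\in\partial\Omega$, choose one facet $F_{i(y)}$
containing $x-y$. Suppose that a nonzero $v\in E$ is orthogonal to all the
normals $u_{i(y)}$. For small $\varepsilon>0$, the points
$x\pm\varepsilon v$ lie in $G$. If $x-y\in\partial\Omega$, then
$x\pm\varepsilon v-y$ stays in the supporting hyperplane containing
$F_{i(y)}$. For every other $y\in\Xi$, it stays outside
$\overline\Omega$. So both points $x\pm\varepsilon v$ lie in $U$, which
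contradicts the choice of $x$.

The vectors $\pi_Eu_{i(y)}$ therefore span $E$. A basis chosen among them
gives a witness, and so does each of its $j!$ orderings. This proves the
claim.

\emph{Step 3: the expected number of witnesses.}
Fix $G$ and indices $i_1,\dots,i_j$ with
\[
 J=|\det(\pi_Eu_{i_1},\dots,\pi_Eu_{i_j})|>0 .
\]
Consider the affine map
\[
 G\times F_{i_1}\times\dots\times F_{i_j}\longrightarrow(\R^d)^j,\qquad
 (x,z_1,\dots,z_j)\longmapsto(y_1,\dots,y_j)=(x-z_1,\dots,x-z_j).
\]
Both sides have dimension $dj$. The map is injective and has Jacobian $J$.
Indeed, the normal coordinates $\ip{u_{i_l}}{y_l}$ depend only on $x$,
through a map with Jacobian $J$. For fixed $x$, the component of $y_l$ in
$u_{i_l}^\perp$ is an isometric image of $z_l$.

The points $y_l$ lie outside the open set $x-\Omega$, so adding them to
$\Xi$ does not affect whether $x$ is covered. By (f) and this change of
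variables, the expected number of witnesses with the given indices is
\[
 J\int_Ge^{-m(x)}\prod_{l=1}^jq_{i_l}(x)\,d\vol_j(x).
\]
Summing over the indices and using \eqref{eq:lip} and \eqref{eq:zon}, we get
\[
 \PP(N_G\ge j!)\le\frac{\EE N_G}{j!}
 \le e^{d-m(x_0)}s^j(ab)^j\omega_j=e^{d-m(x_0)}d^{j/2}\omega_j .
\]
Now
\[
 d^{j/2}\omega_j=\vol_j\bigl(\sqrt d\,B_2^j\bigr)
 \le\int_{\R^j}e^{\pi(d-\|z\|_2^2)}\,dz=e^{\pi d}.
\]
By \eqref{eq:lip}, each vertex of $Q$ is uncovered with probability at most
$e^{d-m(x_0)}$. The cube has $3^d$ nonempty faces, including its vertices.
Hence
\[
 \PP(U\ne\emptyset)\le3^de^{\pi d}e^{d-m(x_0)}\le e^{6d-m(x_0)} .\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{thm:two}}

Keep the normalization of Section~\ref{sec:norm}, and put
$\Omega=\intr(K+T)$. Let $\Xi$ be a Poisson process with intensity function
$1000\,d\,\rho^2$. By Lemma~\ref{lem:energy} and Markov's inequality,
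\begin{equation}\label{eq:size}
 \PP\bigl(\#\Xi>2000\,d\,|K+T|\bigr)\le\frac89 .
\end{equation}
We show that $\Xi+\Omega$ covers $2K$ with probability greater than $9/10$.

For each $x\in K$, fix an integer $k(x)$ and a set $W_x$ as in
Lemma~\ref{lem:surplus}. Call $(n(x),k(x))$ the \emph{type} of $x$. For a
pair $(n,k)$ of positive integers, put
\[
 a=n\sigma,\qquad b=2^{24}d\,k^{16},\qquad
 s=\frac{\sqrt d}{ab}=\frac1{2^{24}k^{16}n\sigma\sqrt d}.
\]
Tile $\R^d$ by closed cubes of side $s$. Let $\mathcal Q_{n,k}$ consist of
those cubes that contain $2x$ for some $x\in K$ of type $(n,k)$. These
families are deterministic, and together they cover $2K$.

\emph{The number of cubes.}
A cube in $\mathcal Q_{n,k}$ has diameter at most $1/\sigma$, the radius of
$B$. So it lies in $2E_n+B\subset2(E_n+B)$. By Lemma~\ref{lem:few} and
$|B|\le(5/(\sigma\sqrt d))^d$,
\begin{equation}\label{eq:count}
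 \#\mathcal Q_{n,k}\le\frac{(2^{20}n^2)^d|B|}{s^d}
 \le\bigl(5\cdot2^{44}k^{16}n^3\bigr)^d
 \le\bigl(e^{33}k^{16}n^3\bigr)^d .
\end{equation}

\emph{The failure probability for one cube.}
Let $Q\in\mathcal Q_{n,k}$, and choose $x$ of type $(n,k)$ with $2x\in Q$.
The restriction of $\Xi$ to $W_x\cap D_k$ is a Poisson process with
intensity function
\[
 p=1000\,d\,\rho^2\,\ind_{W_x\cap D_k}.
\]
By \eqref{eq:layer}, $p\le b\ind_{W_x}$. The set $W_x$ is a union of $n$
translates of $-T$. By \eqref{eq:ball}, each of its hyperplane projections
therefore has $(d-1)$-dimensional volume at most $n\sigma=a$. By
Lemma~\ref{lem:surplus}, $W_x$ lies in $2x-\Omega$ up to a null set, and
\[
 \int_{2x-\Omega}p=1000\,d\int_{W_x\cap D_k}\rho^2\ge50\,d\,k\sqrt n .
\]
Apply Lemma~\ref{lem:holes} to the restricted process, with $x_0=2x$.
Further points of $\Xi$ can only enlarge the covered set, so
\begin{equation}\label{eq:one}
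 \PP(Q\not\subset\Xi+\Omega)\le\exp\bigl(6d-50\,d\,k\sqrt n\bigr).
\end{equation}

\emph{The union bound.}
Since $t\ge1+\log t$ for $t>0$, we have
$e^{-50k\sqrt n}\le e^{-50}k^{-50}n^{-25}$. By \eqref{eq:count} and
\eqref{eq:one},
\begin{align*}
 \PP(2K\not\subset\Xi+\Omega)
 &\le\sum_{n,k\ge1}\bigl(e^{39}k^{16}n^3e^{-50k\sqrt n}\bigr)^d\\
 &\le\sum_{n,k\ge1}\bigl(e^{-11}k^{-34}n^{-22}\bigr)^d
 \le4e^{-11}<\frac1{10}.
\end{align*}
Combine this with \eqref{eq:size}. As $8/9+1/10<1$, some realization of
$\Xi$ has at most $2000\,d\,|K+T|$ points and satisfies
$2K\subset\Xi+\Omega$. Since $|T|=1$, this proves Theorem~\ref{thm:two},
and with it Theorem~\ref{thm:main}. \qed

\begin{thebibliography}{99}\small

\bibitem{AHZ} D.~Aiger, S.~Har-Peled and G.~\v Zu\v zi\'c,
\emph{Hadwiger's covering conjecture in three dimensions},
arXiv:2611.32334 (2026).

\bibitem{AAFM} R.~Arya, S.~Arya, G.~D.~da Fonseca and D.~M.~Mount,
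\emph{Optimal bound on the combinatorial complexity of approximating
polytopes}, arXiv:1910.14459.

\bibitem{AFM} S.~Arya, G.~D.~da Fonseca and D.~M.~Mount,
\emph{Economical convex coverings and applications}, arXiv:2303.08349.

\bibitem{Ball} K.~Ball, \emph{Shadows of convex bodies},
Trans. Amer. Math. Soc. 327 (1991), 891--901.

\bibitem{Bol} V.~G.~Boltyanski, \emph{The problem of illuminating the
boundary of a convex body}, Izv. Mold. Fil. Akad. Nauk SSSR (1960),
no.~10 (76), 77--84.

\bibitem{CHMT} M.~Campos, P.~van Hintum, R.~Morris and M.~Tiba,
\emph{Towards Hadwiger's conjecture via Bourgain slicing},
arXiv:2206.11227.

\bibitem{GP} A.~Giannopoulos and M.~Papadimitrakis, \emph{Isotropic surface
area measures}, Mathematika 46 (1999), 1--13.

\bibitem{Gor} Y.~Gorodzha, \emph{Fractional illumination and the optimal
exponential rate in Hadwiger's covering conjecture},
arXiv:2609.23913 (2026).

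\bibitem{Had} H.~Hadwiger, \emph{Ungel\"oste Probleme Nr.~20},
Elem. Math. 12 (1957), 121.

\bibitem{Hall} P.~Hall, \emph{Introduction to the Theory of Coverage
Processes}, Wiley, 1988.

\bibitem{HSTV} H.~Huang, B.~A.~Slomka, T.~Tkocz and B.-H.~Vritsiou,
\emph{Improved bounds for Hadwiger's covering problem via thin-shell
estimates}, J. Eur. Math. Soc. 24 (2022), 1431--1448.

\bibitem{Jan} S.~Janson, \emph{Random coverings in several dimensions},
Acta Math. 156 (1986), 83--118.

\bibitem{KL} B.~Klartag and J.~Lehec, \emph{Affirmative resolution of
Bourgain's slicing problem using Guan's bound},
Geom. Funct. Anal. 35 (2025).

\bibitem{LP} G.~Last and M.~Penrose, \emph{Lectures on the Poisson Process},
Cambridge University Press, 2017.

\bibitem{Levi} F.~W.~Levi, \emph{\"Uberdeckung eines Eibereiches durch
Parallelverschiebung seines offenen Kerns}, Arch. Math. 6 (1955), 369--370.

\bibitem{Mac} A.~M.~Macbeath, \emph{A theorem on non-homogeneous lattices},
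Ann. of Math. 56 (1952), 269--293.

\bibitem{Nas} M.~Nasz\'odi, \emph{Fractional illumination of convex bodies},
Contrib. Discrete Math. 4 (2009), no.~2, 83--88.

\bibitem{OAI} OpenAI, \emph{Translative covering densities of order
$n\log n$}, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{Petty} C.~M.~Petty, \emph{Surface area of a convex body under
affine transformations}, Proc. Amer. Math. Soc. 12 (1961), 824--828.

\bibitem{Rog} C.~A.~Rogers, \emph{A note on coverings},
Mathematika 4 (1957), 1--6.

\bibitem{RS} C.~A.~Rogers and G.~C.~Shephard, \emph{The difference body of a
convex body}, Arch. Math. 8 (1957), 220--233.

\bibitem{RZ} C.~A.~Rogers and C.~Zong, \emph{Covering convex bodies by
translates of convex bodies}, Mathematika 44 (1997), 215--218.

\bibitem{RSS} L.~Rotem, A.~Schejter and B.~Slomka, \emph{Illumination of real
and complex 1-symmetric convex bodies}, arXiv:2612.09059 (2026).

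\bibitem{Sch} A.~Schejter, \emph{Counterexamples to the complex illumination
conjectures}, arXiv:2612.09159 (2026).

\bibitem{Schneider} R.~Schneider, \emph{Convex Bodies: The Brunn--Minkowski
Theory}, 2nd ed., Cambridge University Press, 2014.

\bibitem{Stein} S.~K.~Stein, \emph{The symmetry function in a convex body},
Pacific J. Math. 6 (1956), 145--148.

\end{thebibliography}
\end{document}
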